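\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HP}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\qed}{\hfill $\square$\medskip}
\newcommand{\pf}{\noindent\textit{Proof: }}

\title{The Cardy--Peschel corner formula for the critical Potts and random-cluster models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
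\maketitle

\begin{abstract}
We consider the critical random-cluster model on the square lattice with cluster weight $1\le q\le4$.
Cardy and Peschel predicted in 1988 that a corner of angle $\alpha$ contributes
$\frac{c}{24}(\frac{\pi}{\alpha}-\frac{\alpha}{\pi})\log n$ to the logarithm of the partition function of a polygon of
size $n$, where $c=c(q)$ is the central charge.

We prove this for all $q\in[1,4]$ and all lattice polygons, with free or wired boundary conditions. This includes the
three- and four-state Potts models. At the next order, the dependence on the side lengths is given by
$-\frac c2\log\det\Delta$. We also prove the full-plane formula of Kov\'acs, Igl\'oi and Cardy for the clusters meeting
a polygon or a segment. For instance, $n$ consecutive Potts spins agree with probability $e^{-an}n^{-c/8+o(1)}$.
The proofs take as input the recent convergence of random-cluster interfaces to SLE and CLE, and need no rate of
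convergence.
\end{abstract}

\begin{center}
{\small {\it 2020 Mathematics Subject Classification.} 60K35 (60J67, 82B20, 82B27).}
\end{center}

\section{Introduction}
\subsection{Background and statement of the main results}
Take the critical $q$-state Potts model, or the critical random-cluster model with $1\le q\le 4$, in a polygon of size
$n$. The logarithm of its partition function has a bulk term and a boundary term, with lattice dependent coefficients.
Cardy and Peschel \cite{CP88} predicted from conformal field theory that the next term is universal: a corner of angle
$\alpha$ should contribute $c\,\theta(\alpha)\log n$, where
\[
 \theta(\alpha):=\frac1{24}\Big(\frac{\pi}{\alpha}-\frac{\alpha}{\pi}\Big),\qquad
 c:=\frac{(3\kappa-8)(6-\kappa)}{2\kappa},\qquad \kappa:=\frac{4\pi}{\arccos(-\sqrt q/2)}.
\]
For $q=2,3,4$ the central charge $c$ equals $\frac12,\frac45,1$. There are companion predictions for strips
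\cite{BCN86,A86} and for the constant term of a rectangle \cite{KV91}.

Kov\'acs, Igl\'oi and Cardy \cite{KIC12} applied this formula to both sides of a contour, and so predicted the
asymptotics of the expectation of $q^{-N}$, where $N$ is the number of clusters meeting the contour. For a segment see
also \cite{S14}, and for the half-plane \cite{C01}. A formal derivative at $q=1$ then gives logarithmic terms in the
expected number of percolation clusters. For a segment the prefactor is $\frac{\sqrt3}{4\pi}$ in the half-plane and
$\frac{5\sqrt3}{32\pi}$ in the full plane. Van den Berg and Conijn \cite{BC15}, whose paper was our starting point,
proved the first value and an upper bound for the second. They worked directly with site percolation on the triangular
lattice. Our aim is to prove the underlying Potts formulas themselves.

The earlier rigorous results on corner terms that we know of rest on determinants. For the discrete Laplacian
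(formally $q=0$) see \cite{DD88,K00,IK22}. The Ising model on a rectangle has been analysed through its exact solution
\cite{H17}, and the central charge of weakly perturbed Ising models with periodic boundary conditions was identified in
\cite{GM13}. These methods do not reach, say, $q=3$. We start instead from the convergence of interfaces to
SLE$_\kappa$ and CLE$_\kappa$, obtained in the recent preprint \cite{O26}. That theorem says nothing directly about
partition functions: it gives macroscopic probabilities up to $o(1)$, whereas we need a quantity of order $n^2$ up to
$o(\log n)$.

We identify the plane with $\CC$. For a finite set $E$ of edges of a square lattice let
\[
 Z(E):=\sum_{\omega\subset E}q^{|\omega|/2-r(\omega)},
\]
where $r(\omega)$ is the number of vertices minus the number of clusters. The normalized summands form the critical
random-cluster measure $\phi_E$ with free boundary conditions. Its limits on $\ZZ^2$ and on $\ZZ\times\ZZ_{\ge0}$ are
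denoted by $\phi$ and $\phi_{\HP}$.

A \emph{lattice polygon} is the interior of a simple closed polygonal curve with vertices in $\ZZ^2$. Its sides may have
any rational direction. Let $\LL$ be either $\ZZ^2$ or its dual lattice, and write $Z(P)$ for $Z(E)$, where $E$ is the set of
edges of $\LL$ contained in $P$. The first choice of $\LL$ gives the free partition function on $\ZZ^2$. By planar duality
the second gives the wired one. For integer $q$ these are the Potts partition functions with free and with fixed
boundary spins, up to a constant factor per vertex and per edge. Let $\det\Delta_P$ be the zeta-regularized determinant of the Dirichlet Laplacian of $P$.

\begin{theorem}\label{thm:CP}
Let $1\le q\le4$. There are a constant $f$, and numbers $\tau(s)$ depending only on the direction of the segment $s$,
such that the following holds.

\noindent(a) For every lattice polygon $P$, with sides $s_j$ and interior angles $\alpha_j$,
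\[
 \log Z(nP)=f|P|\,n^2-n\sum_j\tau(s_j)|s_j|+c\sum_j\theta(\alpha_j)\log n+o(\log n).
\]
(b) Write the error term in (a) as $-\frac c2\log\det\Delta_P+r_P(n)$. If the lattice polygons $P$ and $P'$ can be
deformed into each other through simple polygons, keeping the direction of every side, then $r_P(n)-r_{P'}(n)\to0$.
\end{theorem}

For $\Gamma\subset\CC$ let $N(\Gamma)$ be the number of clusters with a vertex within $\ell^\infty$-distance $\frac12$ of
$\Gamma$. If $\Gamma$ is a union of edges, these are just the clusters intersecting it. For integer $q$, the expectation
$\phi[q^{-N(\Gamma)}]$ is the probability that all Potts spins along $\Gamma$ take one prescribed value. Put
$h:=\frac{6-\kappa}{2\kappa}$.

\begin{theorem}\label{thm:N}
Let $1\le q\le 4$. For every segment $s$ with endpoints in $\ZZ^2$ and every lattice polygon $P$ there are constants
$a_s,a_P$, and for $q<4$ there is a constant $a_{\HP}$, such that
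\begin{align*}
 &(a)& \log\phi[q^{-N(ns)}]&=-a_sn-\frac c8\log n+o(\log n),\\
 &(b)& \log\phi[q^{-N(n\partial P)}]&=-a_Pn+c\sum_j\big(\theta(\alpha_j)+\theta(2\pi-\alpha_j)\big)\log n+o(\log n),\\
 &(c)& \log\phi_{\HP}[q^{-N([0,n])}]&=-a_{\HP}n-2h\log n+o(\log n)\qquad(q<4).
\end{align*}
\end{theorem}

Part (b) is the content of formulas (6) and (8) of \cite{KIC12}. The strip formula of \cite{BCN86,A86}, and the corner
formula for polygons with holes, follow as well; see the Remarks in Section \ref{sec:pf1}.

The derivatives of $c/8$ and $2h$ at $q=1$ are the two percolation prefactors mentioned above. Our estimates are for
fixed $q$, however, and we do not justify this differentiation. Nor do we show that $r_P(n)$ converges.

\subsection{Some introductory computations}\label{sec:intro2}
First we rewrite $q^{-N}$. Let $H$ be a finite connected set of edges, $N$ the number of clusters meeting its vertices, and
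$p_c=\sqrt q/(1+\sqrt q)$. Opening all edges of $H$ lowers the number of clusters by $N-1$. Summing over the states of
these edges gives
\begin{equation}\label{eq:qN}
 \phi(H\text{ is open})=q\,p_c^{|H|}\,\phi[q^{-N}],
\end{equation}
and likewise for $\phi_{\HP}$. By duality, the left side is also the probability that a set of edges is closed.

For a set $X$ of edges let $\phi^X$ be the free measure on the complement of $X$, with the edges of $X$ regarded as
closed. Let $p(A\mid X):=\phi^X(A\text{ is closed})$. Our main object is the \emph{interaction}
\[
 I(A,B\mid X):=\log\frac{p(A\mid X\cup B)}{p(A\mid X)}.
\]
If the complement $E$ of $X$ is finite, then
\[
 I(A,B\mid X)=\log\frac{Z(E)\,Z(E\setminus(A\cup B))}{Z(E\setminus A)\,Z(E\setminus B)},
\]
which is symmetric in $A$ and $B$. For infinite $E$ we take limits through boxes. One of $A\setminus X$ and
$B\setminus X$ will always be finite, so the limits exist. The FKG inequality gives $I\ge0$, and clearly
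\begin{equation}\label{eq:chain}
 I(A\cup S,B\mid X)=I(S,B\mid X)+I(A,B\mid X\cup S).
\end{equation}
Hence $I$ is increasing in $A$ and in $B$, and
\begin{equation}\label{eq:exchange}
 I(A,B\mid X)-I(A,B\mid X\cup S)=I(S,B\mid X)-I(S,B\mid X\cup A).
\end{equation}
Now reveal the clusters of the endpoints of the edges of $B$. The unrevealed edges have a free law. If these clusters do not
touch $A$, then $A$ is therefore closed with conditional probability at least $p(A\mid X\cup B)$. So
\begin{equation}\label{eq:explore}
 I(A,B\mid X)\le-\log\phi^X(A\not\lra B).
\end{equation}

The plan is as follows. Bulk, boundary and corner terms all cancel in $I$. We show that, for two distant pieces of a simply
connected domain, $I$ converges to $c/2$ times the mass of the Brownian loops meeting both pieces. So if we subtract
$c/2$ times a regularized total loop mass from $\log Z$, the difference is additive, up to $o(1)$, under cutting and
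pasting. This forces it to be a quadratic polynomial in $n$, up to $o(\log n)$. The logarithm then comes from the loop
mass alone.

That ratios of partition functions are Radon--Nikodym derivatives of interface laws is an established idea; see
\cite{BBK08,D09}, and especially the introduction of \cite{D15}, where it is observed that convergence to SLE
determines such ratios in a weak sense. We use monotonicity to turn this into a statement about deterministic domains.
Computing a free energy by successive cuts goes back at least to \cite{K00}.

\section{Ingredients from the literature}
We use the FKG inequality, the comparison of boundary conditions, the domain Markov property and finite energy without
further comment; see \cite{G06}. Part (i) of the next lemma is from \cite{DST17}, and for part (ii) see also
\cite[Theorem 1.2]{DMT21}.

\begin{lemma}\label{lem:RSW}
(i) For $1\le q\le4$ the measure $\phi$ is self-dual and has no infinite cluster. There are $C,\beta>0$ such that, given any
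configuration outside an annulus with radii $1\le r<R$, the annulus has an open radial crossing with probability at most
$C(r/R)^\beta$.

\noindent(ii) For $1\le q<4$ the probability of an open crossing of a square is bounded away from $1$, uniformly in its
size and in the boundary conditions on the square.
\end{lemma}

Closing edges makes crossings less likely. So if we cover $A$ by small discs and use FKG and \eqref{eq:explore}, we
get a finite increasing function $\chi$, with $\chi(0+)=0$, such that for all $X$
\begin{equation}\label{eq:far}
 I(A,B\mid X)\le\chi\big(\diam A/\dist(A,B)\big).
\end{equation}

The following is our main input. Theorem \ref{thm:CP} and Theorem \ref{thm:N}(c) use only part (i).

\begin{theorem}[\cite{O26}]\label{thm:SLE}
Let $1\le q\le4$ and let the mesh tend to $0$.

\noindent(i) Let $(D;a,b)$ be a bounded Jordan domain with two marked boundary points. Approximate it by domains bounded by
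simple lattice circuits whose marked parametrizations converge uniformly. With one arc wired and the other free, the
interface converges in law, in the uniform metric on curves, to chordal SLE$_\kappa$ in $(D;a,b)$.

\noindent(ii) Under $\phi$, the loops separating primal from dual clusters converge in law to nested whole-plane
CLE$_\kappa$, which is M\"obius invariant. Here two loop collections are $\eps$-close if there is a partial matching
which covers all loops of spherical diameter above $\eps$ and pairs loops at uniform spherical distance at most $\eps$.
\end{theorem}

For $q=2$ part (i) is due to \cite{CDHKS14}, and for $q=4$ see also \cite{ADHLM26}. The M\"obius invariance was proved in
\cite{KW16,GMQ21}.

Let $\mu=\int_0^\infty\!\int_{\CC}(4\pi t^2)^{-1}P^t_{z}\,d^2z\,dt$ be the Brownian loop measure \cite{LW04}, where $P_z^t$ is
the law of a bridge of duration $t$ from $z$ to $z$, with generator $\Delta$. For closed sets put
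\[
 \Lambda(A,B\mid K):=\mu(\text{loops which meet $A$ and $B$ but not $K$}).
\]
This is conformally invariant. It is finite if $A$ and $B$ are disjoint closed subsets of the sphere and $K$ contains a
segment, as one sees by mapping the complement of the segment to a disc. Let $H_D(a,b)$ denote the boundary Poisson kernel.

\begin{theorem}[Boundary perturbation, \cite{LSW03,LW04}]\label{thm:pert}
Let $4\le\kappa\le6$. Let $D'=D\setminus A$ be obtained from a bounded polygon $D$ by removing the closed piece $A$ cut off by a
crosscut, and let $a,b\in\partial D\setminus A$ not be corners. Let $\prob,\prob'$ be the laws of SLE$_\kappa$ from $a$ to $b$ in
$D,D'$. On the set of curves $\gamma$ which avoid $A$,
\[
 \frac{d\prob'}{d\prob}(\gamma)=\Big(\frac{H_D(a,b)}{H_{D'}(a,b)}\Big)^{h}\exp\Big(\frac c2\Lambda(A,\gamma\mid D^c)\Big).
\]
\end{theorem}

For $\kappa=4$ this is \cite[Proposition 3.1]{KL07}. For $\kappa>4$ it is usually stated for stopped curves
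(\cite[Section 5]{LSW03}, \cite[Section 3.2]{D09}), so we recall the last step. Let $\sigma$ be the time at which $\gamma$ hits or
swallows $A$. Before $\sigma$ the density is the above expression for $\gamma[0,t]$, multiplied by $Q_t^h$. Here $Q_t$ is the
probability that a Brownian excursion from $\gamma(t)$ to $b$ in the remaining domain avoids $A$. By martingale
convergence the density has a limit as $t\uparrow\sigma$, under both laws. If $\gamma$ avoids $A$, then $\gamma(\sigma)$ is a
boundary point outside $A$. When $\gamma$ first comes within distance $r$ of this point, circular arcs around it, with all radii
between $r$ and a constant, separate $A$ from both $\gamma(t)$ and $b$. So $Q_t\to1$ along these times. After $\sigma$ the two
laws evolve identically, and every loop in $D$ meeting $A$ and $\gamma$ already meets $\gamma[0,\sigma]$.

We also use the standard fact that SLE$_\kappa$ stays in any given neighbourhood of a crosscut from $a$ to $b$ with positive
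probability. (For our $\kappa$ this follows from Theorem \ref{thm:SLE}(i) and the box crossing estimates of \cite{DST17}, by
building an open and a dual path along the crosscut.) The last ingredient is the source of the function $\theta$.

\begin{theorem}[\cite{BS88}]\label{thm:heat}
Let $\Omega$ be a bounded connected open set with polygonal boundary and angles $\alpha_j\in(0,2\pi]$, and put
$\Theta(\Omega):=\sum_j\theta(\alpha_j)$. For some $\beta>0$, as $t\to0$,
\[
 \Tr e^{t\Delta_\Omega}=\frac{|\Omega|}{4\pi t}-\frac{|\partial\Omega|}{8\sqrt{\pi t}}+\Theta(\Omega)+O(e^{-\beta/t}).
\]
Both sides of a slit count towards $|\partial\Omega|$.
\end{theorem}

\section{Proof of Theorems \ref{thm:CP} and \ref{thm:N}}
We first show that it suffices to control third differences. Write $\nabla_kg(n):=g(n+k)-g(n)$. The first step of the proof is a discrete form of a theorem of Whitney \cite{W57}.

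\begin{lemma}\label{lem:diff}
Let $g:\NN\to\RR$ and $\delta>0$, and suppose that $\nabla_i\nabla_j\nabla_kg(n)\to0$, uniformly in $0\le i,j,k\le\delta n$.
Then $g(n)=an^2+bn+t(n)$, where $t(n')-t(n)\to0$ whenever $n\to\infty$ with $n'/n\ge1$ bounded. In particular
$t(n)=o(\log n)$.
\end{lemma}

\pf We claim that if all $(d+1)$-fold differences of $g$ inside a long integer interval $[0,L]$ are at most $\eta$ in
absolute value, then $g$ is within $O_d(\eta)$ of a polynomial of degree at most $d$ on that interval. This is clear for $d=0$.
For $d\ge1$ let $m=\lfloor L/(d+2)\rfloor$. By induction, $\nabla_mg$ is within $O(\eta)$ of $\nabla_m\Pi$ for a polynomial $\Pi$
of degree at most $d$. So $g-\Pi$ is within $O(\eta)$ of an $m$-periodic function $u$. For $0\le x<m$, the average of
$\nabla_{y_1}\cdots\nabla_{y_{d+1}}u(x)$ over $0\le y_i<m$ is $O(\eta)$. It also equals $\pm(u(x)-\bar u)$, where $\bar u$ is the mean
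of $u$. This proves the claim.

Now let $n_k=(1+\delta')^k$ with $\delta'$ small. By the claim, $g(n)=a_kn^2+b_kn+t_k+o(1)$ on $[n_k,n_{k+2}]$. Comparing on
the overlaps gives $a_{k+1}-a_k=o(n_k^{-2})$, $b_{k+1}-b_k=o(n_k^{-1})$ and $t_{k+1}-t_k=o(1)$. Therefore
$a_k=a+o(n_k^{-2})$ and $b_k=b+o(n_k^{-1})$, and $t(n)=t_k+o(1)$ on $[n_k,n_{k+2}]$. \qed

Next we state the limit of the interaction. An \emph{obstacle} is a closed set $K$, with sides of rational direction, of
one of three types:
\begin{center}
(I) the complement of a bounded simple polygon;\\
(II) a closed bounded simple polygon;\qquad (III) a segment.
\end{center}
Two obstacles are \emph{$\eps$-close} if they have the same type, corresponding sides are parallel, and corresponding vertices
are within distance $\eps$. Two segments must also lie on the same line. This defines convergence of obstacles.

For types I and II, a \emph{cap} of $K$ is the closure of one of the two parts into which a polygonal crosscut, with rational
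directions, divides $K^c$. For type III it is a segment prolonging $K$. If $A$ is a cap, then $K\cup A$ is again an obstacle.

In Sections \ref{sec:thin}--\ref{sec:ext} the lattice is $n^{-1}\LL$. For a closed set $U$ we write $[U]$ for the set of edges
meeting $U$, and $U^\eps$ for the closed $\eps$-neighbourhood of $U$. Limits may be taken along subsequences.

\begin{proposition}\label{prop:key}
Let $A_n,B_n$ be caps of obstacles $K_n$, with $A_n$ bounded. Suppose that $A_n\to A$ and $B_n\to B$ in Hausdorff distance, and
that the obstacles $K_n$, $K_n\cup A_n$, $K_n\cup B_n$ converge to $K$, $K\cup A$, $K\cup B$. Suppose that $A$ and $B$ are
disjoint, and that each is a cap of $K$ or a subset of $\partial K$. Then
\[
 I_n:=I([A_n],[B_n]\mid[K_n])\longrightarrow\frac c2\,\Lambda(A,B\mid K).
\]
\end{proposition}

\subsection{Thin layers}\label{sec:thin}
Closing a layer of width $\eps$ along the boundary changes $\log Z$ by order $\eps n^2$. We show that it hardly changes
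interactions. Call an edge set $X$ \emph{$\eps$-adapted} to $K$ if $[K']\subset X\subset[K^\eps]$ for some obstacle $K'$ which is
$\eps$-close to $K$.

\begin{lemma}\label{lem:thin}
Let $K$ be an obstacle and $\rho,\eta>0$. For all small $\eps$ and then all large $n$, we have $I(S,Y\mid X)\le\eta$
whenever $X$ is $\eps$-adapted to $K$, $S\subset[K^\eps]$ and $\dist(S,Y)\ge\rho$.
\end{lemma}

\pf \emph{Reduction to a rectangle.} Divide $\partial K$ into segments shorter than $\rho/10$, using $k$ points which
include the vertices. Take $r$ smaller than all these segments, with $k\chi(8r/\rho)\le\eta/2$. For each segment, and each side of it
on which $K^c$ lies, use coordinates $(x,y)$ in which the segment is $[0,w]\times\{0\}$ and that side is $y>0$. Consider the rectangle
$R=(r/2,w-r/2)\times(0,d)$. Choose $d<r/2$ so small that these rectangles are disjoint and each $\overline R$ meets $K$ only along
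its bottom. Given $\eps\ll d$ and $X$, move the bottom of $R$ to the parallel side of $K'$, which lies at some height
$y_0\in[-\eps,\eps]$.

Keep only the segments within distance $\rho/10$ of $S$, and their rectangles. Let $S_0$ consist of the edges meeting the lateral
sides of these rectangles, and the edges of $S\setminus X$ contained in none of them. Then $S_0$ is covered by at most $k$ discs of radius $2r$
around division points, all at distance at least $\rho/2$ from $Y$. By \eqref{eq:chain} and \eqref{eq:far},
$I(S_0,Y\mid X)\le\eta/2$.

Fix one rectangle $R$. As its direction is rational, for large $n$ there is a lattice translation in the $y$-direction of some length
$\delta\in[3\eps,4\eps]$. Let $E_j$ be the set of edges contained in $R\cap\{y>y_0+j\delta\}$, and let $L=E_0\setminus E_1$ be the
bottom layer. After closing $S_0$ we treat the rectangles one at a time, using \eqref{eq:chain}. So it remains to show
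\begin{equation}\label{eq:cup}
 I(S',Y\mid X')=O(\eps)
\end{equation}
when $S'\subset L$, $X'\cap E_0\subset L$, and $X'$ contains all edges meeting the bottom or a lateral side of $R$.

\emph{Comparison of layers.} For $E\subset E_0$ let $\phi_E^1$ be the measure on $E$ in which the vertices within distance
$1/n$ of the top of $R$ are wired. Put
\[
 J(T,E):=\log\phi_E(T\text{ is closed})-\log\phi^1_E(T\text{ is closed})\ge0 .
\]
Then $J(T\cup T',E)=J(T,E)+J(T',E\setminus T)$. Edges outside $E_0\cup X'$ touch $E_0$ only at the top vertices. Hence the restrictions of
$\phi^{X'}$ and $\phi^{X'\cup Y}$ to $E=E_0\setminus X'$ both lie stochastically between $\phi_E$ and $\phi_E^1$. Therefore
\[
 I(S',Y\mid X')\le J(S',E_0\setminus X')\le J(L,E_0).
\]
Translating down by $j\delta$ turns $(E_j\setminus E_{j+1},E_j)$ into the layer $L$ in a rectangle with a lower top. By the same comparison of
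boundary conditions, $J(E_j\setminus E_{j+1},E_j)\ge J(L,E_0)$. Summing over $0\le j<m:=\lfloor d/(2\delta)\rfloor$ gives
\[
 m\,J(L,E_0)\le J(E_0\setminus E_m,E_0)\le-\log\phi^1_{E_0}(\text{top}\not\lra E_0\setminus E_m).
\]
The last inequality is proved like \eqref{eq:explore}, by revealing the clusters of the top. By Lemma \ref{lem:RSW}(i) and FKG, the
right side is bounded in terms of $w/d$. This proves \eqref{eq:cup}. \qed

If $A$ or $B$ lies in $\partial K$, Lemma \ref{lem:thin} gives $I_n\to0$, which is Proposition \ref{prop:key} in that case. From now on
both are caps. A triple $(K',A',B')$ of closed sets is an \emph{$\eps$-thickening} of $(K,A,B)$ if $K'\subset K^\eps$, $A'\subset A^\eps$,
$B'\subset B^\eps$, and if $K'$, $K'\cup A'$, $K'\cup B'$ contain neighbourhoods of $K$, $A$, $B$ respectively.

\begin{lemma}\label{lem:stable}
For every $\eta>0$ there is $\eps>0$ such that every $\eps$-thickening satisfies, for large $n$,
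\[
 \big|I([A'],[B']\mid[K'])-I_n\big|\le\eta,\qquad\big|\Lambda(A',B'\mid K')-\Lambda(A,B\mid K)\big|\le\eta .
\]
\end{lemma}

\pf The second bound follows by dominated convergence. For the first, note that for large $n$ we have $K_n\subset K'$, and adding
$A_n$ to $A'$ and $B_n$ to $B'$ does not change the interaction. Enlarge $A_n$ to $A'$, and then $B_n$ to $B'$. By \eqref{eq:chain} and
Lemma \ref{lem:thin} for $K\cup A$ and $K\cup B$, both changes are small. Next write $[K']=S_1\cup S_2$, where $S_1$ is at distance at
least $\dist(A,B)/4$ from $[B']$, and $S_2$ is at least as far from $[A']$. Add $S_1$ to $[K_n]$. The change is small by
\eqref{eq:exchange} and Lemma \ref{lem:thin} for $K$ and $K\cup A$. Finally add $S_2$, exchanging the roles of $A$ and $B$. \qed

\subsection{Proof of Proposition \ref{prop:key} for type I}\label{sec:int}
There are arbitrarily thin thickenings which consist of an obstacle of type I and two caps, all with horizontal and vertical sides. By Lemma
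\ref{lem:stable} we may therefore assume that all sides are horizontal or vertical. Then the edges outside $[K_n]$, and those outside
$[K_n\cup A_n]$, approximate $D=K^c$ and $D'=D\setminus A$ in the sense of Theorem \ref{thm:SLE}(i).

Let $W$ be a closed arc of $\partial D$, disjoint from $A$, whose endpoints $a,b$ are not corners. Let $\phi^W$ be $\phi^{[K_n]}$
conditioned on the boundary edges along $W$ being open. Let $\prob_n$ and $\prob_n'$ be the laws of the interface $\gamma$ in the two lattice domains, with
$W$ wired. Put
\[
 u_n:=\phi^W([A_n]\text{ is closed}),\qquad \lambda:=h\log\frac{H_D(a,b)}{H_{D'}(a,b)}.
\]
Given $\gamma$, the edges on its free side which it does not touch have the free law. Let $X_\gamma$ be the complement of this set of edges.
Conditioning $\phi^W$ on $[A_n]$ being closed gives the corresponding measure in the smaller domain. So if $\mathcal T$ is the event that
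$\gamma$ stays in a given closed set disjoint from $A$, then for large $n$
\begin{equation}\label{eq:RN}
 u_n\,\frac{\prob'_n(\mathcal T)}{\prob_n(\mathcal T)}=\EE_n\big[\,p([A_n]\mid X_\gamma)\;\big|\;\mathcal T\,\big].
\end{equation}
Our closed sets will be $t$-neighbourhoods of arcs from $a$ to $b$. For all but countably many small $t$, Theorem \ref{thm:SLE}(i) shows that
$\prob_n(\mathcal T)$ and $\prob'_n(\mathcal T)$ converge to their SLE values, which are positive. By Theorem \ref{thm:pert},
\begin{equation}\label{eq:RN2}
 \frac{\prob'_n(\mathcal T)}{\prob_n(\mathcal T)}\longrightarrow
 e^{\lambda}\,\EE\big[e^{\frac c2\Lambda(A,\gamma\mid K)}\;\big|\;\mathcal T\big].
\end{equation}

First take $\mathcal T=\{\gamma\subset W^t\}$. On this event $[K_n]\subset X_\gamma\subset[K_n\cup W^t]$. By Lemma \ref{lem:thin}, the right side of
\eqref{eq:RN} equals $p([A_n]\mid[K_n])$ up to a factor close to $1$. Also
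$0\le\Lambda(A,\gamma\mid K)\le\Lambda(A,W^t\mid K)$, which tends to $0$ with $t$. Hence
\begin{equation}\label{eq:Dob}
 \log p([A_n]\mid[K_n])-\log u_n\longrightarrow\lambda .
\end{equation}

Now fix $\eta>0$ and a small $\eps$. Choose a crosscut $\zeta\subset B^{\eps/2}\setminus B$ of $D$ which separates $B$ from
$D\setminus B^{\eps/2}$. Let $a,b$ be its endpoints and $W$ the boundary arc between them which meets $B$. Take
$\mathcal T=\{\gamma\subset\zeta^t\}$, with $t$ so small that $\zeta^t\subset B^{3\eps/4}\setminus B$. On this event $B$ lies on the wired
side of $\gamma$ and $D\setminus B^\eps$ on the free side. So, for the lattice curve and for SLE respectively,
\[
 [K_n\cup B_n]\subset X_\gamma\subset[K_n\cup B^\eps],\qquad
 \Lambda(A,B\mid K)\le\Lambda(A,\gamma\mid K)\le\Lambda(A,B^\eps\mid K).
\]
Apply Lemma \ref{lem:thin} to $K\cup B$. If $\eps$ is small enough, \eqref{eq:RN} and \eqref{eq:RN2} give, for large $n$,
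\[
 \Big|\log p([A_n]\mid[K_n\cup B_n])-\log u_n-\lambda-\frac c2\Lambda(A,B\mid K)\Big|\le\eta .
\]
Subtracting \eqref{eq:Dob}, for the same arc $W$, completes the proof for type I. \qed

\subsection{Proof of Proposition \ref{prop:key} for types II and III}\label{sec:ext}
Theorem \ref{thm:SLE}(i) does not apply to exterior domains. We will express $I$ through macroscopic events in the full plane, and then move the point at
infinity. In this subsection diameters, and neighbourhoods $U^t$, refer to the chordal metric on the sphere; thickenings keep their meaning.

For a continuum $U$ let $\mathcal E(U,t,\delta)$ be the event that every cluster with a vertex in $U^t$ has diameter at most $\delta$.
This event is decreasing. Let $\mathcal N(U,t,\delta)$ be the event that every loop meeting $U^t$ has diameter at most $\delta$. Call
$(t,\delta)$ \emph{regular} for $U$ if $s\mapsto\prob_{\rm CLE}(\mathcal N(U,t+s,\delta-s))$ is continuous at $0$. This function is monotone, so
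$(t+s,\delta-s)$ is regular for all but countably many $s$.

\begin{lemma}\label{lem:mob}
Let $U_1,\dots,U_k$ be continua with connected union. Let $(t_i,\delta_i)$ be regular for $U_i$, with
$\delta:=\max\delta_i<\frac1{10}\min\diam U_i$. Then
\[
 \lim_{n\to\infty}\phi\Big(\bigcap_i\mathcal E(U_i,t_i,\delta_i)\Big)
 =\frac12\,\prob_{\rm CLE}\Big(\bigcap_i\mathcal N(U_i,t_i,\delta_i)\Big)>0 .
\]
In particular, the limit does not change if one rotation of the sphere is applied to all $U_i$.
\end{lemma}

\pf Draw the lattice loops as disjoint simple curves. They cut the plane into closed regions, each within $O(1/n)$ of one primal or dual
cluster. The regions are the vertices of a tree whose edges are the loops. The regions meeting $U_i^{t_i}$ form a subtree, and its edges are the loops
meeting $U_i^{t_i}$.

Suppose that $\mathcal N:=\bigcap_i\mathcal N(U_i,t_i,\delta_i)$ occurs. Each loop of this subtree has a small side, of diameter at most
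$\delta_i$. Orient the edge towards the other side. A region has at most one outgoing edge, because two large sides cannot be disjoint. There is
no infinite directed path, because the small sides increase along it and only finitely many loops exceed a given diameter. So the subtree
has a unique sink. The sink has diameter at least $\diam U_i-2\delta>\delta$, and the other regions have diameter at most $\delta_i$. The
same argument for $\bigcup_iU_i^{t_i}$ and $\delta$ shows that the sink is the same for all $i$.

The sink is either dual or primal. So $\mathcal N$ is the disjoint union of two events: that for every $i$ all primal regions meeting $U_i^{t_i}$ have diameter at
most $\delta_i$, and the same for dual regions. Up to changes of $O(1/n)$ in $t_i$ and $\delta_i$, the first event is
$\bigcap_i\mathcal E(U_i,t_i,\delta_i)$, and self-duality maps it to the second. Theorem \ref{thm:SLE}(ii) and regularity now give the limit.
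For positivity, cover the sphere by finitely many very small discs and use Lemma \ref{lem:RSW}(i) and FKG. \qed

Let $K$ be of type II and fix $\eta>0$. Let $\Phi$ be a rotation of the sphere which sends $\infty$ to an interior point of $K$. Then
$\Phi^{-1}(K)$ is the complement of a bounded Jordan domain. Choose an obstacle $\tilde K$ of type I, with disjoint caps $\tilde A,\tilde B$, such
that the image of $(\tilde K,\tilde A,\tilde B)$ under $\Phi$ is a sufficiently thin thickening of $(K,A,B)$. Apply Lemma \ref{lem:stable} to both triples, and use
Section \ref{sec:int} and the conformal invariance of $\Lambda$. We find $s_0>0$ such that, for $s,t\in(0,s_0]$ and large $n$,
\begin{align}
 \Big|I([\tilde A^t],[\tilde B^t]\mid[\tilde K^s])-\frac c2\Lambda(A,B\mid K)\Big|&\le\eta,\label{eq:side1}\\
 \big|I([\Phi\tilde A^t],[\Phi\tilde B^t]\mid[\Phi\tilde K^s])-I_n\big|&\le\eta.\label{eq:side2}
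\end{align}
We take $s_0$ small compared with the diameters of $\tilde K,\tilde A,\tilde B$ and with $\dist(\tilde A,\tilde B)$. Fix $(t,\delta)$, regular for $\tilde A$ and
$\tilde B$, with $t+\delta<s_0$. Put $\mathcal E_A=\mathcal E(\tilde A,t,\delta)$ and $\mathcal E_B=\mathcal E(\tilde B,t,\delta)$. We claim that, for large
$n$ and every $X$,
\begin{equation}\label{eq:sandwich}
 I([\tilde A^{t/2}],[\tilde B^{t/2}]\mid X)\le\log\frac{\phi^X(\mathcal E_A\cap\mathcal E_B)}{\phi^X(\mathcal E_A)\,\phi^X(\mathcal E_B)}
 \le I([\tilde A^{s_0}],[\tilde B^{s_0}]\mid X).
\end{equation}
It suffices to treat $X$ with finite complement, since the probabilities pass to the infinite-volume limit by monotonicity. Let $\xi$ be a possible value,
on $\mathcal E_A$, of the union of the clusters with a vertex in $\tilde A^t$. Let $\bar\xi$ be the set of edges with an endpoint in $\xi$. Then
$[\tilde A^{t/2}]\subset\bar\xi\subset[\tilde A^{s_0}]$, and $\xi$ has probability $q^{|\xi|/2-r(\xi)}p(\bar\xi\mid X)$. Define $\xi'$ in the same way for $\tilde B$. The same formula for
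$\xi\cup\xi'$ shows that the joint probability of $\xi$ and $\xi'$ is the product of their probabilities times $\exp I(\bar\xi,\bar\xi'\mid X)$. Since $I$ is increasing,
summation gives \eqref{eq:sandwich}. The claim holds equally with all sets replaced by their images under $\Phi$.

Let $\mathcal D$ be one of $\mathcal E_A$, $\mathcal E_B$, $\mathcal E_A\cap\mathcal E_B$, and let $\mathcal D'$ be the corresponding event for the
images. Put
\[
 v_n(s):=\phi^{[\tilde K^s]}(\mathcal D),\qquad v_n'(s):=\phi^{[\Phi\tilde K^s]}(\mathcal D').
\]
Both are bounded away from $0$, by FKG and Lemma \ref{lem:mob}. Given $s<s'$, choose $(t',\delta')$ regular for $\tilde K$ with $s<t'<t'+\delta'<s'$ and
$\delta'<\delta$. Condition on $\mathcal E(\tilde K,t',\delta')$ and on the union $\xi$ of the clusters with a vertex in $\tilde K^{t'}$. These clusters are too small to violate
$\mathcal D$. The other edges have law $\phi^{\bar\xi}$, where $[\tilde K^s]\subset\bar\xi\subset[\tilde K^{s'}]$. Since $\mathcal D$ is decreasing,
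\[
 v_n(s)\le\phi\big(\mathcal D\mid\mathcal E(\tilde K,t',\delta')\big)\le v_n(s').
\]
The same holds for $v_n'$, and by Lemma \ref{lem:mob} the two middle terms have the same limit. So the open intervals
\[
 \Big(\liminf_n\,\min\{v_n(s),v_n'(s)\},\ \limsup_n\,\max\{v_n(s),v_n'(s)\}\Big),\qquad 0<s<s_0,
\]
are disjoint, and all but countably many are empty. Choose $s$ for which they are empty for all three events $\mathcal D$. Then the middle term of
\eqref{eq:sandwich} with $X=[\tilde K^s]$, and its counterpart for the images, have the same limit. By \eqref{eq:side1} and \eqref{eq:side2},
$\limsup_n|I_n-\frac c2\Lambda(A,B\mid K)|\le2\eta$. This settles type II.

For type III, thicken the three segments to adjacent thin rectangles of equal width. These form an obstacle of type II with two caps, and Lemma
\ref{lem:stable} finishes the proof. \qed

\subsection{Cutting and pasting}\label{sec:cut}
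We return to the lattice $\LL$ of mesh $1$. For an obstacle $K$ of type I put
\[
 F(K):=\log Z(K^c),\qquad M(K):=\int_1^\infty\Tr e^{t\Delta_{K^c}}\,\frac{dt}t .
\]
So $M(K)$ is the $\mu$-mass of the loops of duration at least $1$ which avoid $K$. For types II and III put
\[
 F(K):=\log\phi(\text{all edges meeting $K$ are closed}),\qquad
 M(K):=\int_1^\infty\big(w_{[0,1]}(t)-w_K(t)\big)\frac{dt}t,
\]
where $w_K(t):=(4\pi t)^{-1}\int P_z^t(\text{the loop meets }K)\,d^2z$. The integral converges. Indeed, the loops which meet exactly one of $[0,1]$ and
$K$ and leave a large disc have finite mass, by the finiteness of $\Lambda$, and so do the loops of duration at least $1$ inside the disc.

For a polygon $P$, scaling, Theorem \ref{thm:heat} and the Mellin transform formula for the zeta function give
\begin{equation}\label{eq:M1}
 M(nP^c)=\frac{|P|}{4\pi}n^2-\frac{|\partial P|}{4\sqrt\pi}n+\Theta(P)(2\log n-\gamma_E)-\log\det\Delta_P+o(1),
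\end{equation}
where $\gamma_E$ is Euler's constant. For compact $K$ we have $w_{nK}(t)=w_K(t/n^2)$. Also $w_K(t)\to0$ as $t\to\infty$, because points are polar. Hence
$M(nK)=M(K)-\int_{1/n^2}^1w_K(t)\,dt/t$. For small $t$, up to an exponentially small error, $w_K(t)$ is the difference of the heat traces of $Q$ and $Q\setminus K$,
where $Q$ is a large square. So
\begin{equation}\label{eq:M2}
 M(nK)=(\text{a quadratic polynomial in }n)+2\Theta(K^c)\log n+o(1),
\end{equation}
where $\Theta(K^c)$ is the sum of $\theta$ over the angles of $K^c$.

Now put $G:=F-\frac c2M$. This function is invariant under translations by $\ZZ^2$. In the setting of Proposition \ref{prop:key},
\begin{equation}\label{eq:add}
 G(nK_n)-G(n(K_n\cup A_n))-G(n(K_n\cup B_n))+G(n(K_n\cup A_n\cup B_n))\longrightarrow0 .
\end{equation}
Indeed, this combination of values of $F$ is $I_n$. The same combination of values of $M$ is the mass of the loops of duration at least $n^{-2}$ which meet $A_n$ and
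$B_n$ but not $K_n$. It tends to $\Lambda(A,B\mid K)$ by dominated convergence, since almost every loop avoids the vertices and crosses every side that it touches.

For a domain $\Omega$ we write $G(\Omega)$ instead of $G(\Omega^c)$. Fix the oriented directions of the $m$ sides of a lattice polygon, with unit normals $\nu_i$. A vector
$x\in\RR^m$ places side $i$ on the line $\langle z,\nu_i\rangle=x_i$. Let $\mathcal C$ be the open cone of those $x$ which give a simple polygon with these oriented
directions. Let $\Omega(x)$ denote its interior throughout, or its exterior throughout. Let $\mathcal L$ be the set of $x\in\RR^m$ for which consecutive lines meet in
$\ZZ^2$. This is a lattice of full rank, since the directions are rational.

\begin{lemma}\label{lem:third}
For every $x^0\in\mathcal C$ there is $\delta>0$ such that $\nabla_u\nabla_v\nabla_w\,G(\Omega(x))\to0$ as $n\to\infty$, uniformly over
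$x,u,v,w\in\mathcal L$ with $|x-nx^0|,|u|,|v|,|w|\le\delta n$.
\end{lemma}

\pf By passing to subsequences we may assume that $x/n$, $u/n$, $v/n$, $w/n$ converge, so that \eqref{eq:add} applies below. We move one side at a
time. With $u^i:=(u_1,\dots,u_i,0,\dots,0)$,
\[
 \nabla_uG(\Omega(x))=\sum_{i=1}^mD_i(x),\qquad D_i(x):=G(\Omega(x+u^i))-G(\Omega(x+u^{i-1})).
\]
We fix $u$ and $i$, and show that $\nabla_v\nabla_wD_i\to0$.

Let $R(x)$ be the open rectangle, parallel to side $i$ of $\Omega(x)$, which extends $rn$ beyond both endpoints of this side and $r'n$ to both sides of it. We choose
$r$ small, then $r'\ll r$, then $\delta\ll r'$. Then the boundary of either domain in $D_i(x)$ meets $R(x)$ in a single arc of three segments, which ends on the long sides of
$R(x)$. So the two domains meet $R(x)$ in simple polygons $U(x)$ and $U'(x)$. They differ by a trapezoid inside $R(x)$. Apply \eqref{eq:add} to the larger
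domain, with this trapezoid as one cap and the part outside $R(x)$ as the other. This gives
\[
 D_i(x)=G(U(x))-G(U'(x))+o(1).
\]

It remains to show that $\nabla_v\nabla_wG(U(x))\to0$; the proof for $U'$ is the same. View side $i$ of $\Omega(x)$ as horizontal. Its length $\ell(x)$ is linear in $x$. Its
endpoints lie in $\ZZ^2$, and each end of $U(x)$ has a fixed shape and a fixed position relative to the nearby endpoint. Let $\ell_0=\frac23n\ell(x^0)$. Let $U_-$ be the part of $U(x)$
to the left of the vertical line which lies $\ell_0$ to the right of the left endpoint, and define $U_+$ symmetrically. By \eqref{eq:add},
\begin{equation}\label{eq:chop}
 G(U(x))=G(U_-)+G(U_+)-G(U_-\cap U_+)+o(1).
\end{equation}
Up to translations by $\ZZ^2$, the polygons $U_\pm$ do not depend on $x$. So only the rectangle $U_-\cap U_+$, of length $2\ell_0-\ell(x)$, contributes to
$\nabla_v\nabla_w$. Up to such translations, the four rectangles that occur are the longest one and those obtained from it by cutting off a length $|\ell(v)|$ on the left, a length $|\ell(w)|$ on
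the right, or both. One more application of \eqref{eq:add} ends the proof. \qed

Lemmas \ref{lem:third} and \ref{lem:diff} show that, for every obstacle $K$ of type I or II with vertices in $\ZZ^2$,
\begin{equation}\label{eq:G}
 G(nK)=a n^2+bn+t_K(n),
\end{equation}
with $t_K$ as in Lemma \ref{lem:diff}. The same is true for a segment $K$. In that case \eqref{eq:add}, applied to prolongations at the two ends, says directly that
the second differences of $n\mapsto G(nK)$, with steps at most $n$, tend to $0$. With \eqref{eq:M1} and \eqref{eq:M2} we obtain, for all three types,
\begin{equation}\label{eq:F}
 F(nK)=a(K)n^2+b(K)n+c\,\Theta(K^c)\log n+o(\log n).
\end{equation}

\subsection{Proof of Theorem \ref{thm:CP}}\label{sec:pf1}
(a) By \eqref{eq:F} with $K=P^c$, we only have to identify the two leading coefficients. The first is $f|P|$, where $f$ is the bulk free energy. For a segment $s$, finite
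energy gives $a(s)=0$. Define $\tau(s)$ by $b(s)=-2\tau(s)|s|$; it depends only on the direction of $s$.

Suppose that a chord $s$ with endpoints in $\ZZ^2$ cuts $P$ into $P_1$ and $P_2$. Then $Z(nP_1)Z(nP_2)/Z(nP)$ is the probability, in $nP$, that all edges meeting $ns$ are closed. Its logarithm is
$-2\tau(s)|s|n+o(n)$. Indeed, the two end pieces of length $\eps n$ cost $O(\eps n)$, and for the middle piece the presence of $\partial(nP)$ matters only by $O_\eps(1)$, by
\eqref{eq:far}. Consequently
\[
 V(P):=b(P^c)+\sum_j\tau(s_j)|s_j|
\]
satisfies $V(P)=V(P_1)+V(P_2)$. For a lattice triangle $T$ we have $V(2T)=2V(T)$ by definition, and $V(-T)=V(T)$ by symmetry. But three chords cut $2T$ into four translates of
$\pm T$, so $V(2T)=4V(T)$. Hence $V(T)=0$, and by triangulation $V(P)=0$ for every $P$.

\smallskip\noindent
(b) For $x\in\mathcal C\cap\mathcal L$ let $t_x$ be the remainder in \eqref{eq:G} for the interior $\Omega(x)$. By \eqref{eq:M1} we must show that $t_x(n)-t_{x'}(n)\to0$ when $x$ and $x'$ lie in the same
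component of $\mathcal C$. The directions of the points of $\mathcal L$ are dense. So it suffices to treat $x,x'$ whose directions are close to that of a given $x^0\in\mathcal C$. Replacing $x$ by a multiple changes
$t_x$ by $o(1)$. We may therefore assume that $x$ and $x'$ are within $\delta k/10$ of $kx^0$ for some integer $k$, with $\delta$ from Lemma \ref{lem:third}.

Fix a large integer $L$ and consider, on the finite grid $0\le i\le2$, $0\le j\le L+2$, the function
\[
 g_n(i,j):=G\big(n\,\Omega((L+i)x+j(x'-x))\big).
\]
By Lemma \ref{lem:third}, at scale $nLk$, its third differences tend to $0$. By linear algebra it is within $o(1)$ of a polynomial $\Pi_n$ of total degree at most $2$. On the line $j=0$ we have, by \eqref{eq:G},
\[
 g_n(i,0)=an^2(L+i)^2+bn(L+i)+t_x(n)+o(1),\qquad i=0,1,2 .
\]
Extrapolating from these three points to $i=-L$ gives $\Pi_n(-L,0)=t_x(n)+o(1)$. The line $j=L+i$ also passes through $(-L,0)$, and it gives
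$\Pi_n(-L,0)=t_{x'}(n)+o(1)$. \qed

\noindent{\bf Remarks:} (1) Remove from $P$ finitely many disjoint closed lattice polygons and segments $K_i\subset P$. By \eqref{eq:far}, the logarithm of the partition function of the dilated domain is
$\log Z(nP)+\sum_iF(nK_i)+O(1)$. So by \eqref{eq:F} the corner formula also holds for polygons with holes and slits.

\noindent(2) Let $f_n$ be the free energy per unit length of the strip of width $n$, let $P_k=(0,k)\times(0,1)$, and put $d_n(k)=\log Z(nP_{k+1})-\log Z(nP_k)$. For $k'>k$ the difference
$d_n(k')-d_n(k)$ is an interaction between the two ends of $nP_{k'+1}$. By \eqref{eq:far}, $d_n(k)\to nf_n$ as $k\to\infty$, uniformly in $n$. Moreover
$\log\det\Delta_{P_k}=-\pi k/12+\text{const}+o(1)$; see \cite{DD88}. Theorem \ref{thm:CP} therefore gives the formula of \cite{BCN86,A86}:
\[
 f_n=fn-2\tau([0,1])+\frac{\pi c}{24\,n}+o(1/n).
\]

\subsection{Proof of Theorem \ref{thm:N}}
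(a), (b) Let $\Gamma$ be $s$ or $\partial P$, and take for $\LL$ the dual lattice. Let $H$ be the set of edges of $\ZZ^2$ whose duals meet $n\Gamma$. It is connected, and its vertices are those within
$\ell^\infty$-distance $\frac12$ of $n\Gamma$. By periodicity along the sides, $|H|$ is a constant times $n$, up to $O(1)$. By self-duality, $\log\phi(H\text{ is open})$ equals $F(ns)$ in case (a). In case (b) it equals
$F(nP^c)+F(n\overline P)$, because the edges inside and outside $n\partial P$ have no vertex in common. Now use \eqref{eq:qN} and \eqref{eq:F}. The coefficient of $n^2$ vanishes by finite energy, and for the segment
$\Theta=2\theta(2\pi)=-\frac18$.

\smallskip\noindent
(c) Take $\LL=\ZZ^2$. For integers $l,b$ consider the lattice rectangle $R=[-b,l+b]\times[0,b]$. Let $y(l,b)$ be the logarithm of the probability, under the free measure on $R$, that all edges of $[0,l]$ are open. Put
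\[
 \psi(l,b):=y(l,b)-h\log H_R(0,l).
\]
We allow $b=\infty$, in which case $H_R(0,l)=1/(\pi l^2)$. By \eqref{eq:qN}, Lemma \ref{lem:diff} and finite energy, it suffices to show that the second differences of $\psi(\cdot,\infty)$ at $n$, with steps at most
$n/10$, tend to $0$.

Apply \eqref{eq:Dob} to two nested rectangles of this form, with $W=[0,l]$. By Bayes' formula it says that $\psi(l,b)-\psi(l,b')\to0$ when $l\to\infty$ while $b/l$ and $b'/l$ stay in a compact subset of
$(0,\infty)$. This extends to $b'=\infty$. Indeed, given that $[0,l]$ is open, it is connected to the outside of $R$ with $\phi_{\HP}$-probability $O((l/b)^\beta)$. Revealing the clusters of the outside therefore shows that
$0\le y(l,\infty)-y(l,b)=O((l/b)^\beta)$ for large $b/l$. The ratio of the two Poisson kernels also tends to $1$ as $b/l\to\infty$.

So we may take $b=\lfloor\eps n\rfloor$, and it is enough to show that the second differences of $\psi(\cdot,b)$ are small when $\eps$ is small. For the Poisson kernel this holds because
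$\log H_R(0,l)=-\pi l/b-2\log b+\text{const}+o(1)$ as $l/b\to\infty$. Next,
\[
 y(l,b)=\log Z(R')-\log Z(R)-\frac l2\log q,
\]
where $R'$ is the graph $R$ with $[0,l]$ contracted to one vertex. Inequality \eqref{eq:explore} holds in $R'$, counting only paths which avoid the contracted vertex. The reason is that $Z$ factorizes over subgraphs which share a single
vertex, so the exploration need not continue through it. By Lemma \ref{lem:RSW}(ii), in both graphs such an open path covers a horizontal distance $n/10$ with probability $O(e^{-\beta'/\eps})$, for some $\beta'>0$. The same bound therefore holds for the interaction of any
two edge sets this far apart. Now cut off the two ends as in \eqref{eq:chop}, with $\ell_0=\lfloor 2n/3\rfloor$, and treat the middle rectangle as we did there. This shows that the second differences of $\log Z(R')$ and $\log Z(R)$ are
$O(e^{-\beta'/\eps})$. Letting $\eps\to0$ completes the proof. \qed

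\end{document}
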